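\documentclass[a4paper]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ul}{\underline}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Sym}{Sym}

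\title{Automorphic characteristic classes of bundles with fibre a connected sum of products of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a rational model for the classifying space of smooth bundles with fibre the punctured connected sum of $g$ copies of $S^n\times S^n$, valid in all degrees, for every $g$ and every $n\ge3$.
It consists of the cochains of an arithmetic group with coefficients in algebraic representations, with the differential twisted by signature classes.
We deduce that the Serre spectral sequence of the Torelli fibration degenerates if $2g\le n$, and that its tempered cuspidal part always degenerates.
In particular, Siegel cusp forms of any degree $g$ give non-zero characteristic classes of smooth bundles with closed fibre, which are not polynomials in Miller--Morita--Mumford classes.
For topological bundles we obtain an untwisted model for every smoothable $2$-connected fibre of dimension $6$ or at least $8$.
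The main step is to show that spaces of self-embeddings are arithmetic subgroups of algebraic $\infty$-groups.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the rational characteristic classes of smooth bundles with fibre $W_g=\#_g(S^n\times S^n)$, or with fibre the complement $W_{g,1}$ of an open disc in $W_g$.
Throughout, $n\ge3$ and $g\ge1$, and we assume $g\ge2$ if $n$ is even.
Cohomology has rational coefficients unless others are shown.

The classes in question form the rings
\[
H^*(B\Diff^+(W_g))\qquad\text{and}\qquad H^*(B\Diff_\partial(W_{g,1})).
\]
In degrees that are small compared with $g$, these rings are generated by the generalised Miller--Morita--Mumford (MMM) classes \cite{GRW}.
For $g=1$ and $n$ odd, McGarry-Furriol \cite{MF} found classes of a different kind, given by modular forms.
That argument rests on the fact that $\mathrm{SL}_2(\Z)$ has virtual cohomological dimension $1$, so that the relevant spectral sequence has no room for differentials.
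In higher genus the differentials have to be understood, and this is our aim.

Let $H=H_n(W_g;\Q)$.
Let $G_g$ be the algebraic group of isometries of its intersection form, which is $\mathrm{Sp}_{2g}$ for $n$ odd and $\mathrm{O}_{g,g}$ for $n$ even.
The isometries induced by diffeomorphisms form a Zariski dense arithmetic subgroup $\Gamma_g\le G_g(\Q)$ \cite{Kreck}.
For a finite-index subgroup $\Delta\le\Gamma_g$, a superscript $\Delta$ indicates the diffeomorphisms that act on $H$ through $\Delta$.
Those acting trivially form the Torelli group $\Tor_\partial(W_{g,1})$, and we have the Serre spectral sequence
\begin{equation}\label{ss}
E_2^{p,q}=H^p\bigl(\Delta;H^q(B\Tor_\partial(W_{g,1}))\bigr)\Longrightarrow H^{p+q}(B\Diff^\Delta_\partial(W_{g,1})).
\end{equation}

The flat bundle $H\otimes\C$ over $B\Gamma_g$ carries a Hermitian form of signature $(g,g)$.
Let $\xi$ be a maximal positive subbundle.
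The \emph{signature classes} are
\[
\sigma_j=\mathrm{ch}_{j/2}(\xi)\in H^j(\Gamma_g),\qquad j>0,\quad j\equiv 2n \pmod 4 .
\]
We write $\Omega^*(\Delta;-)$ for polynomial differential forms on $B\Delta$ with local coefficients, and we represent each $\sigma_j$ by a closed form.
The main result is as follows.

\begin{theorem}\label{main}
There is a commutative differential graded algebra (cdga) $\fB$ of algebraic $G_g$-representations, together with equivariant derivations $\partial_j$ of degree $1-j$ for $j=2n,2n+4,\dotsc$, with the following properties.
\begin{enumerate}
\item The cohomology of $\fB$ is isomorphic to $H^*(B\Tor_\partial(W_{g,1}))$ as a representation of $\Gamma_g$.
\item For every finite-index subgroup $\Delta\le\Gamma_g$,
\begin{equation}\label{model}
\Bigl(\Omega^*(\Delta;\fB),\ d+\sum_{j\ge 2n}\sigma_j\,\partial_j\Bigr)
\end{equation}
is a cdga model for $B\Diff^\Delta_\partial(W_{g,1})$.
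Its filtration by form degree induces the spectral sequence \eqref{ss}.
\end{enumerate}
\end{theorem}

Thus the unstable cohomology of $\Delta$ interacts with the Torelli space only through the signature classes.
To state the consequences, let $H^*_{\mathrm{temp}}(\Delta;V)\subseteq H^*(\Delta;V\otimes\C)$ be the part of the cuspidal cohomology that comes from tempered representations of $G_g(\R)$; see Section~\ref{sec:ss}.

\begin{theorem}\label{degeneration}
Let $\Delta\le\Gamma_g$ have finite index.
\begin{enumerate}
\item The differentials $d_r$ of \eqref{ss} vanish for $2\le r<2n$.
If $2g\le n$, then they all vanish, so that
\[
H^*(B\Diff^\Delta_\partial(W_{g,1}))\cong H^*\bigl(\Delta;H^*(B\Tor_\partial(W_{g,1}))\bigr)
\]
as graded vector spaces.
\item For all $g$ and $n$, the subspace $H^p_{\mathrm{temp}}\bigl(\Delta;H^q(B\Tor_\partial(W_{g,1}))\bigr)$ consists of permanent cycles, and it injects into $E_\infty^{p,q}\otimes\C$.
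\item If $n$ is odd and $g$ is large enough in terms of $n$, then $H^*(\Delta)\to H^*(B\Diff^\Delta_\partial(W_{g,1}))$ is not injective.
In particular, the twisting in \eqref{model} cannot be removed.
\end{enumerate}
\end{theorem}

From this we obtain characteristic classes of bundles with closed fibre.
Put $\rho=\lfloor n/2\rfloor-\lfloor n/4\rfloor$, which is at least $1$.
For a partition $\lambda$ with at most $g$ rows, let $V_\lambda\subseteq H^{\otimes|\lambda|}$ be the associated irreducible representation of $G_g$.

\begin{theorem}\label{closed}
Suppose that $\lambda$ has at most $\rho$ columns if $n$ is odd, and at most $\rho$ rows if $n$ is even.
For some $q\ge0$ there is a map
\[
\Phi_\lambda\colon H^*(\Delta;V_\lambda)\longrightarrow H^{*+q}(B\Diff^\Delta(W_g)),
\]
equal to the pullback map if $\lambda$ is empty, with the following properties.
It is injective if $2g\le n$.
For all $g$ and $n$, its complexification is injective on $H^*_{\mathrm{temp}}(\Delta;V_\lambda)$, and the image of this subspace meets the subring generated by the MMM classes only in zero.
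\end{theorem}

We point out two special cases.
\begin{enumerate}[label=(\roman*)]
\item Let $n$ be odd.
The Siegel cusp forms for $\Delta$ of weight $(\lambda_1+g+1,\dotsc,\lambda_g+g+1)$ generate holomorphic discrete series, and they embed in $H^{g(g+1)/2}_{\mathrm{temp}}(\Delta;V_\lambda)$ \cite[Chapter VI]{FC}.
Hence every non-zero cusp form with weights between $g+1$ and $g+1+\rho$ gives a non-zero characteristic class of smooth $W_g$-bundles.
For instance, there is a cusp form of degree $11$, weight $12$ and level one \cite{BFW}.
So $H^{66}(B\Diff^+(W_{11}))$ is not spanned by products of MMM classes, for any odd $n\ge3$.
\item Let $n$ be even and $n\ge4g$.
Then $H^*(\Gamma_g;V_\lambda)$ embeds in $H^*(B\Diff^+(W_g))$ for every $\lambda$.
\end{enumerate}

For topological bundles no twisting occurs, and the fibre can be much more general.

\begin{theorem}\label{top}
Let $M$ be a closed $2$-connected smoothable manifold of dimension $m\ge6$, $m\ne7$, and let $W$ be the complement of an open disc in $M$.
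Let $\Gamma$ be the image of $\pi_0\Homeo^+(M)$ in the automorphism group of the semisimplification of $H_*(M;\Q)$, and let $T$ be the homotopy fibre of $B\Homeo_\partial(W)\to B\Gamma$.
Then $B\Homeo_\partial(W)$ has a cdga model $\Omega^*(\Gamma;\fA)$, where $\fA$ is a cdga of algebraic representations of the Zariski closure of $\Gamma$.
There is an isomorphism of graded vector spaces
\[
H^*(B\Homeo_\partial(W))\cong H^*(\Gamma;H^*(T)),
\]
and the map $H^*(\Gamma)\to H^*(B\Homeo^+(M))$ is injective.
\end{theorem}

For example, take $M=(S^n)^d$ with $n$ odd and $d\ge2$.
Then all the rational cohomology of the finite-index subgroup of $\mathrm{SL}_d(\Z)$ studied in \cite{MF} survives on topological $M$-bundles.

All four theorems rest on Theorem~\ref{arithmetic}, which says that a monoid of self-embeddings of $W$ is an arithmetic subgroup of an algebraic $\infty$-group.
Self-embeddings differ from diffeomorphisms by the diffeomorphisms of a disc, and this difference is measured by certain characteristic classes.
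We do not need to know these classes.
It is enough that they are additive under boundary connected sum, because this lets us study them in large genus, where Borel's stability theorem applies.

\paragraph{Relation to other results}
Berglund and Zeman \cite{BZ} describe the cohomology of the classifying space for fibrations as that of an arithmetic group with algebraic coefficients.
Theorems~\ref{main} and~\ref{top} are counterparts of their result for manifold bundles.

Kupers and Randal-Williams \cite{KRalg} proved that $H^*(B\Tor_\partial(W_{g,1}))$ is an algebraic representation for $g\ge2$.
This describes the second page of \eqref{ss}.
They also control the differentials in degrees that are small compared with $g$ \cite{KRtor}.
Outside that range, the closest earlier result is Krannich's appendix to \cite{Tsh}.
It shows that $H^*(\Delta)\to H^*(B\Diff^\Delta(W_g))$ is injective in a range of degrees depending on $n$, and Tshishiku uses it to produce unstable classes.
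Theorems~\ref{main}--\ref{closed} have no restriction on the degree.

The combination of embedding calculus with the fibre sequence of Section~\ref{sec:additive} is due to Weiss \cite{WeissDalian} and Kupers \cite{Kupers}.
Willwacher \cite{Will} describes automorphisms of rationalised configuration spaces of parallelised manifolds by graph complexes.
Krannich and Kupers \cite{KKpont} use rationalised embedding calculus to decompose variants of $B\Homeo_\partial(W)$ over the classifying space for fibrations; this is the work closest to Theorem~\ref{top}.
Our Theorem~\ref{diagrams} adapts the arithmeticity theorem of Sullivan and Wilkerson \cite{Sull,Wilk} to diagrams, in the language of To\"en \cite{Toen}.

We do not compute $H^*(\fB)$.
Nor do we obtain a full model for the closed manifold $W_g$, or for smooth bundles with an arbitrary $2$-connected fibre.
In particular, we do not settle the question from \cite{MF} about smooth bundles with fibre a product of more than two spheres.

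\section{Algebraic $\infty$-groups}\label{sec:groups}

In this section we define algebraic $\infty$-groups, and we compute the cohomology of their arithmetic subgroups.

We work with $\infty$-categories, so all limits, colimits and fibres are the homotopy ones.
An $\infty$-group is a group-like monoid in spaces.
By a \emph{ring} we mean a finitely generated commutative $\Q$-algebra, and a \emph{prestack} is a functor from rings to spaces.
Homotopy groups, Postnikov sections and classifying spaces of prestacks are formed ring by ring.
We write $\mathcal Y_R$ for the restriction of a prestack $\mathcal Y$ to $R$-algebras.
We write $C^*(\mathcal Y)$ for the $E_\infty$-algebra of derived global sections of its structure sheaf $\mathcal O$.
A map from a space $Y$ to $\mathcal Y(\Q)$ induces maps $C^*(\mathcal Y_R)\to C^*(Y;R)$.

Algebraic groups are linear and defined over $\Q$.
A \emph{vector group} is a functor $R\mapsto V\otimes R$ with $V$ finite-dimensional.
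We use the following standard facts; for the last one see \cite[Chapter 4]{PR}.
\begin{enumerate}[label=(A\arabic*)]
\item A homomorphism of vector groups, over any ring, is linear.
A commutative unipotent group is a vector group.
\item If a sequence of group-valued functors $1\to L'\to L\to L''\to1$ is exact on every ring, and $L'$ and $L''$ are algebraic groups, then so is $L$.
Indeed, a lift of the universal point of $L''$ identifies the functor $L$ with $L'\times L''$.
\item Arithmetic groups are finitely generated.
They are preserved by intersection with closed subgroups and by surjective homomorphisms of algebraic groups.
Any finite subset of an algebraic representation lies in a lattice that is invariant under a given arithmetic group.
Arithmetic subgroups of unipotent groups are Zariski dense.
\end{enumerate}

\begin{definition}
A homomorphism from a discrete group to the rational points of an algebraic group is \emph{arithmetic} if it has finite kernel and its image is an arithmetic subgroup.

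An \emph{algebraic $\infty$-group} is a group object $\cG$ in prestacks such that $\pi_0\cG$ is an algebraic group and $\pi_i\cG$ is a vector group for all $i\ge1$.
A map of $\infty$-groups $\Lambda\to\cG(\Q)$ is \emph{arithmetic} if it is so on $\pi_i$ for all $i\ge0$.
\end{definition}

For $i\ge1$ the condition says that $\pi_i\Lambda$ is finitely generated and that $\pi_i\Lambda\otimes\Q\cong\pi_i\cG(\Q)$.

\begin{lemma}\label{extension}
Let $1\to V\to L\to L''\to1$ be an extension of algebraic groups, with $V$ a vector group.
Suppose that an extension $1\to\pi'\to\pi\to\pi''\to1$ maps to its rational points, and that the two outer maps are arithmetic.
Then the middle map is arithmetic.
\end{lemma}
\begin{proof}
The kernel is finite, so we may replace $\pi$ by its image.
It meets $V$ in a lattice, and its image in $L''$ is arithmetic.
Choose an arithmetic subgroup $\Theta$ of $L(\Q)$.
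After passing to finite-index subgroups, $\pi$ and $\Theta$ have the same image in $L''$.
Then $\pi$ has finitely many generators $v_i\theta_i$ with $v_i\in V$ and $\theta_i\in\Theta$.
Choose a $\Theta$-invariant lattice $V_0\subset V$ containing $\Theta\cap V$ and the $v_i$.
Both $\pi$ and $\Theta$ have finite index in $V_0\Theta$.
\end{proof}

\begin{lemma}\label{unipotent}
Let $\Lambda\to\cG(\Q)$ be arithmetic, and let $\pi_0\cG$ be unipotent.
Then $H^*(B\Lambda)$ is degreewise finite-dimensional, and $C^*((B\cG)_R)\to C^*(B\Lambda;R)$ is an equivalence for every ring $R$.
\end{lemma}
\begin{proof}
Suppose first that $B\cG=K(V,i)$ for a vector group $V$.
Then the cohomology of either side is the free graded-commutative $R$-algebra on $V^\vee$ in degree $i$ \cite[Lemme 2.2.5]{Toen}.

In general, $\pi_0\cG$ acts unipotently on each $\pi_i\cG$.
So the Postnikov tower of $B\cG$ refines to a tower of principal fibrations with fibres $K(V,i)$, with finitely many stages for each $i$.
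Pulling the filtrations back to $\pi_*\Lambda$ gives a tower for $B\Lambda$ with fibres $K(\pi,i)$, where $\pi\to V$ is arithmetic.
The claim follows for each stage by comparing the Leray--Serre spectral sequences.
In any given degree, the cohomology of both sides is that of a finite stage.
\end{proof}

\begin{proposition}\label{formality}
Let $\Lambda\to\cG(\Q)$ be arithmetic.
Let $G$ be the quotient of $\pi_0\cG$ by its unipotent radical, let $\Gamma\le G(\Q)$ be the image of $\pi_0\Lambda$, and let $T$ be the fibre of $f\colon B\Lambda\to B\Gamma$.
There is a connected, degreewise finite-dimensional cdga $\fA$ of algebraic $G$-representations, and an equivalence
\[
\fA\simeq f_*\Q
\]
of commutative algebras in local systems of complexes on $B\Gamma$.
Under the resulting equivalence $C^*(B\Lambda)\simeq\Omega^*(\Gamma;\fA)$, the map $C^*(B\cG)\to C^*(B\Lambda)$ is the inclusion of $\fA^G$.
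The Serre spectral sequence of $f$ degenerates at the second page.
\end{proposition}
\begin{proof}
By the Levi decomposition, $\pi_0\cG(R)\to G(R)$ is surjective for every $R$.
So the fibre of $p\colon B\cG\to BG$ over any $R$-point is $(B\mathcal N)_R$, where $\mathcal N$ consists of the components of $\cG$ in the unipotent radical.
The map $\Omega T\to\mathcal N(\Q)$ is arithmetic by (A3).
Hence this fibre has cochains $C^*(T)\otimes R$, by Lemma~\ref{unipotent}.

It follows that the cochains of the fibres form a commutative algebra $p_*\mathcal O$ in quasi-coherent complexes on $BG$, that is, in the derived category of $G$-representations.
Its global sections are $C^*(B\cG)$, and its pullback to $B\Gamma$ maps by an equivalence to $f_*\Q$.
In characteristic zero it can be represented by a cdga \cite[\S4.5.4]{HA}.
Representations of $G$ are semisimple, so Sullivan's construction of the minimal model can be carried out equivariantly, and we let $\fA$ be the result.
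It has finite type because $T$ is rationally a nilpotent space of finite type.

Semisimplicity also shows that the global sections are $\fA^G$, and that $\fA$ is equivalent to $H^*(\fA)$ as a complex of representations.
The latter gives the degeneration.
\end{proof}

In particular $H^*(B\cG)=H^*(\fA)^G$ is a subring of $H^*(B\Lambda)$.
We call its elements \emph{algebraic classes}.
Applying the proposition to a product shows that $H^*(B\cG\times B\cG')=H^*(B\cG)\otimes H^*(B\cG')$.

\section{Automorphisms of diagrams of spaces}\label{sec:diagrams}

In this section we show that the automorphisms of a finite diagram of simply connected spaces form an arithmetic subgroup of an algebraic $\infty$-group.

Let $Y$ be a simply connected space with finitely generated homotopy groups.
Let $\ul Y$ be the prestack that sends $R$ to the space of $E_\infty$-algebra maps $C^*(Y)\to R$.
The minimal model shows that $\ul Y(R)$ is simply connected with $\pi_i\ul Y(R)=\pi_iY\otimes R$.
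Hence the construction commutes with Postnikov sections, and $C^*(\ul Y_R)\simeq C^*(Y;R)$ by Lemma~\ref{unipotent}.
For two such spaces we obtain
\begin{equation}\label{maps}
\Map(\ul Y_R,\ul Y'_R)\simeq\Map_{R\text{-alg}}\bigl(C^*(Y';R),C^*(Y;R)\bigr)\simeq\Map(Y,\ul Y'(R)).
\end{equation}
Mapping spaces of diagrams are ends, so \eqref{maps} also holds for diagrams of such spaces.

Let $\cC$ be an $\infty$-category with finitely many objects up to equivalence, whose mapping spaces have degreewise finitely generated integral homology.
Let $X$ be a presheaf on $\cC$ whose values are simply connected and have finitely generated homotopy groups.
We put $\cG_X(R)=\Aut(\ul X_R)$.
We say that $X$ is \emph{finite} if it is built from representable presheaves by finite colimits.

\begin{theorem}\label{diagrams}
If $X$ is finite, then $\cG_X$ is an algebraic $\infty$-group and $\Aut(X)\to\cG_X(\Q)$ is arithmetic.
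The subgroup of $\pi_0\cG_X$ that acts trivially on all the vector spaces $\pi_jX(c)\otimes\Q$, for $j\ge2$ and $c\in\cC$, is unipotent.
\end{theorem}
\begin{proof}
Let $X_j$ be the $j$th Postnikov section of $X$, and write $\Lambda_j=\Aut(X_j)$ and $\cG_j=\cG_{X_j}$.
By \eqref{maps}, the endomorphisms of $(\ul X_j)_R$ form the space $\Map(X,\ul X_j(R))$.
As $X$ is finite, the connectivity of $\cG_X(R)\to\cG_j(R)$ tends to infinity with $j$, uniformly in $R$.
The same holds for $\Aut(X)\to\Lambda_j$.
So it suffices to prove the conclusions for each $X_j$.
We use induction on $j$, starting from $X_1\simeq*$.

Let $\Pi=\pi_jX$, a presheaf of finitely generated abelian groups.
Put
\[
F=\Map(X_{j-1},K(\Pi,j+1))\qquad\text{and}\qquad E^i=H^i(X_{j-1};\Pi).
\]
By the hypothesis on $\cC$, the presheaf of integral chains of $X_{j-1}$ has a free resolution with finitely many generators in each degree.
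One constructs it by repeatedly killing the lowest homology group.
Hence $E^i$ is finitely generated, and $H^i(X_{j-1};\Pi\otimes R)=E^i\otimes R$.
Likewise, $\End(\Pi)$ is additively finitely generated, and the $R$-linear endomorphisms of $\Pi\otimes R$ are $\End(\Pi)\otimes R$.
So $\mathbf P(R)=(\End(\Pi)\otimes R)^\times$ is an algebraic group, and $\Aut(\Pi)\to\mathbf P(\Q)$ is arithmetic.

The presheaf $X_j$ is equivalent to the data of $X_{j-1}$, of $\Pi$, and of the $k$-invariant $k\in F$.
Thus $B\Lambda_j$ is the component of $k$ in the homotopy orbits of $\Lambda_{j-1}\times\Aut(\Pi)$ acting on $F$.
This gives exact sequences of groups
\begin{gather*}
\pi_{i+1}\Lambda_{j-1}\to E^{j-i}\to\pi_i\Lambda_j\to\pi_i\Lambda_{j-1}\to E^{j+1-i}\qquad(i\ge1),\\
\pi_1\Lambda_{j-1}\to E^{j}\to\pi_0\Lambda_j\to\operatorname{Stab}(k)\to1,
\end{gather*}
where $\operatorname{Stab}(k)$ is the stabiliser of $k\in E^{j+1}$ in $\pi_0\Lambda_{j-1}\times\Aut(\Pi)$.

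The same reasoning applies to the presheaf of prestacks $(\ul X_j)_R$.
By \eqref{maps} and (A1), it gives the same exact sequences with $\cG_j(R)$, $E^i\otimes R$ and $\mathbf P(R)$ in place of $\Lambda_j$, $E^i$ and $\Aut(\Pi)$.
They are natural in $R$, and they receive maps from the sequences above.

By induction and (A1), the outer maps in the first sequence are linear maps of vector groups.
By (A1) and (A2), $\pi_i\cG_j$ is therefore a vector group for $i\ge1$.
It is the rationalisation of the finitely generated group $\pi_i\Lambda_j$, by the five lemma.

The action of $\pi_0\cG_{j-1}\times\mathbf P$ on $E^{j+1}\otimes R$ is natural in $R$, so it is an algebraic representation.
Let $L''$ be the stabiliser of $k\otimes1$, which is a closed subgroup.
The torsion subgroup of $E^{j+1}$ is finite, so $\operatorname{Stab}(k)\to L''(\Q)$ is arithmetic by (A3).
The second sequence presents $\pi_0\cG_j$ as an extension of $L''$ by a vector group.
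Hence $\pi_0\cG_j$ is algebraic by (A2), and the map to it from $\pi_0\Lambda_j$ is arithmetic by Lemma~\ref{extension}.

Finally, the kernel of $\pi_0\cG_j\to\pi_0\cG_{j-1}\times\mathbf P$ is a vector group.
This gives the last statement.
\end{proof}

\section{Self-embeddings and homeomorphisms}\label{sec:emb}

In this section we apply Theorem~\ref{diagrams} to embedding calculus, and we prove Theorem~\ref{top}.

Let $M$ be a closed $2$-connected smooth manifold of dimension $m\ge6$.
Let $W$ be the complement of an open disc in $M$, and let $Z\subset\partial W$ be a disc of dimension $m-1$.
We write $\Emb(W)$ for the $\infty$-group of those self-embeddings of $W$ that fix $Z$ and are isotopic, relative to $Z$, to a diffeomorphism fixing $\partial W$.
Its topological analogue is equivalent to $\Homeo_\partial(W)$, by isotopy extension and the Alexander trick.

Consider the $\infty$-category of spin $m$-manifolds whose boundary is the interior $\mathring Z$ of $Z$, and of spin embeddings that fix the boundary.
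We regard $W$ as an object by deleting the rest of $\partial W$.
Its space of spin structures relative to $Z$ is contractible.
Let $\cC$ be the full subcategory on the manifolds
\[
U_l=\mathring Z\times[0,1)\ \sqcup\ \{1,\dotsc,l\}\times\R^m ,
\]
and let $\cC_k$ be the one on those with $l\le k$.
Let $E_W$ be the presheaf on $\cC$ of spin embeddings into $W$.
Its value at $U_l$ is equivalent to a principal $\mathrm{Spin}(m)^l$-bundle over the space of ordered configurations of $l$ points in $W$.
So it is simply connected and of finite type.

By Smale's theorem, $W$ is obtained from a collar on $Z$ by attaching handles of index at most $m-3$.
The convergence theorem of embedding calculus therefore takes the following form.

\begin{theorem}[\cite{GW,GK,BdBW,KKfound}]\label{convergence}
The connectivity of the map from the space of self-embeddings of $W$ fixing $Z$ to $\End(E_W|\cC_k)$ tends to infinity with $k$.
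The same holds for topological embeddings.
\end{theorem}

The topological case is from \cite{KKfound}.
The spin structures play no role here: adding them replaces each side by a fibre over the contractible space of spin structures on $W$.

\begin{theorem}\label{arithmetic}
There is an algebraic $\infty$-group $\cG_W$ with an arithmetic map $\Emb(W)\to\cG_W(\Q)$.
The reductive quotient of $\pi_0\cG_W$ is the Zariski closure of the image of $\pi_0\Emb(W)$ in the automorphism group of the semisimplification of $H_*(W;\Q)$.
If $m\ne7$, then the same statements hold with $\Homeo_\partial(W)$ in place of $\Emb(W)$.
\end{theorem}
\begin{proof}
Write $\Lambda=\Emb(W)$ and $X=E_W|\cC_k$.
We first check that $X$ is finite.
Let $A_0,\dotsc,A_k$ be disjoint closed subsets of the interior of a manifold $U$.
A configuration of at most $k$ points misses one of them.
So $E_U|\cC_k$ is the colimit of the presheaves of the manifolds $U\setminus\bigcup_{i\in S}A_i$, over the non-empty subsets $S\subseteq\{0,\dotsc,k\}$.
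Take the $A_i$ to be parallel cocores of a handle of top index, or to be components if $U=U_l$ with $l>k$.
Induction on the handles, as in the proof of \cite[Theorem 5.1]{WeissEmb}, now reduces to the representable case.
Thus Theorem~\ref{diagrams} applies to $X$.

By the $h$-cobordism theorem, an invertible self-embedding is isotopic to a diffeomorphism fixing $Z$.
Since $\pi_0\Diff_\partial(D^{m-1})$ is finite, $\pi_0\Lambda$ has finite index in the group of isotopy classes of invertible self-embeddings.
By Theorem~\ref{convergence}, the map $\pi_0\Lambda\to\pi_0\cG_X(\Q)$ is therefore arithmetic for large $k$.
Let $L_k$ be the Zariski closure of its image, and let $\cG^{(k)}\subseteq\cG_X$ consist of the components in $L_k$.

The algebra $C^*(W;R)$ is the homotopy fixed points of $\mathrm{Spin}(m)$ acting on $C^*(X(U_1);R)$.
So $L_k$ acts algebraically on $H_*(W)$.
We claim that the kernel $N_k$ of this action is unipotent.

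Call a representation of $\pi_0\Lambda$ \emph{tensorial} if its composition factors are subquotients of tensor powers of $H_*(W)$.
We may assume that self-embeddings fix a collar on $Z$, and with it a configuration $S$ of $l$ points.
They then act on the fibre sequences
\[
Y\to E_W(U_{l+1})\to E_W(U_l)\qquad\text{and}\qquad\mathrm{Spin}(m)\to Y\to W\setminus S,
\]
and the action on $\mathrm{Spin}(m)$ is trivial.
The homology of $W\setminus S$ is the sum of $H_*(W)$ and a trivial representation.
By Quillen's spectral sequence, the rational homotopy groups of $W\setminus S$ are naturally filtered by subquotients of tensor powers of its homology.
Induction on $l$ shows that each $\pi_jE_W(U_l)\otimes\Q$ is tensorial.
A Zariski dense subgroup has the same subrepresentations and intertwiners as its closure, so $N_k$ acts unipotently on all these vector spaces.
The claim now follows from the last part of Theorem~\ref{diagrams}.

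For large $k$, the map $L_{k+1}\to L_k$ is surjective.
Its kernel lies in $N_{k+1}$ and has a finite arithmetic subgroup, so it is trivial by (A3).
For $i\ge1$, the group $\pi_i\cG^{(k)}$ is the vector group on $\pi_i\Lambda\otimes\Q$ once $k$ is large.
So $\cG_W=\lim_k\cG^{(k)}$ is an algebraic $\infty$-group, and $\Lambda\to\cG_W(\Q)$ is arithmetic.
As $N_k$ is unipotent, the unipotent radical of $L_k$ is the kernel of its action on the semisimplification of $H_*(W)$.

In the topological case, $\mathrm{Spin}(m)$ is replaced by the universal cover of $\mathrm{STop}(m)$.
Its homotopy groups are finitely generated for $m\ge6$, $m\neq7$ \cite{Kupers}, and the rest of the proof is unchanged.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{top}]
The map $\pi_0\Homeo_\partial(W)\to\pi_0\Homeo^+(M)$ is surjective, so the two groups have the same image $\Gamma$.
Theorem~\ref{arithmetic} and Proposition~\ref{formality} give the model and the degeneration.
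Hence $H^*(\Gamma)\to H^*(B\Homeo_\partial(W))$ is injective, and this map factors through $H^*(B\Homeo^+(M))$.
\end{proof}

We also need to know that $\cG_W$ is compatible with gluing.
Fix two disjoint copies of $\mathring Z$ in $\mathring Z\times\{1\}$.
Attaching two manifolds to $\mathring Z\times[0,1)$ along these copies defines the boundary connected sum $\natural$.
It is a functor in both variables, and it preserves $\cC$.

\begin{proposition}\label{gluing}
The map $\natural\colon\Emb(W)\times\Emb(W')\to\Emb(W\natural W')$ extends to a map of algebraic $\infty$-groups $\cG_W\times\cG_{W'}\to\cG_{W\natural W'}$.
\end{proposition}
\begin{proof}
Let $\otimes$ be the Day convolution of presheaves on $\cC$ with respect to $\natural$.
The natural map $E_W\otimes E_{W'}\to E_{W\natural W'}$ is an equivalence.
Indeed, both sides are the colimit of $E_{U\natural U'}$ over the pairs of open subsets $U\subset W$ and $U'\subset W'$ that lie in $\cC$.
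This follows from \cite[Theorem A.3.1]{HA}, since the open subsets in question that contain a given finite configuration form a cofiltered poset.

The group $\cG_W\times\cG_{W'}$ acts on the presheaf of prestacks $\ul{E_W}\otimes\ul{E_{W'}}$.
Cochains take colimits to limits, so by Lemma~\ref{unipotent} the cochains of this presheaf over $R$ are $C^*(E_{W\natural W'};R)$.
By \eqref{maps} we obtain a homomorphism to $\lim_k\cG_{E_{W\natural W'}|\cC_k}$ which extends $\natural$.
It lands in $\cG_{W\natural W'}$ because it respects Zariski closures.
\end{proof}

\section{Additive characteristic classes}\label{sec:additive}

We return to the manifolds $W_{g,1}$.
In this section we show that an additive class is the sum of a signature class and an algebraic class.

Write $\cE_g=B\Emb(W_{g,1})$, and let $I_g\subseteq H^*(\cE_g)$ be the subring of algebraic classes.
By Theorem~\ref{arithmetic}, the reductive group that occurs in Proposition~\ref{formality} is $G_g$.
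Let $S$ be the polynomial Hopf algebra on primitive generators $\sigma_j$, for $j>0$ and $j\equiv2n\pmod 4$.
We put $\sigma_j=0$ for all other $j$.
We use Borel's theorem in the following uniform version; see \cite[Theorem 2.3]{KRtor}.

\begin{theorem}[\cite{Borel,TshBorel}]\label{borel}
For an algebraic representation $V$ of $G_g$, the map $S\otimes V^{G_g}\to H^*(\Gamma_g;V)$ is an isomorphism in a range of degrees that tends to infinity with $g$ and does not depend on $V$.
\end{theorem}

Together with Proposition~\ref{formality}, this shows that the product map $S\otimes I_g\to H^*(\cE_g)$ is an isomorphism in the same range.

\begin{definition}
A family of classes $x_g\in H^j(\cE_g)$, with $j>0$ fixed, is \emph{additive} if $\natural^*x_{g+h}=x_g\otimes1+1\otimes x_h$ in $H^j(\cE_g\times\cE_h)$ for all $g$ and $h$.
\end{definition}

\begin{proposition}\label{additive}
For an additive family of degree $j$ there is a rational number $\ell$ such that $x_g-\ell\sigma_j\in I_g$ for every $g$.
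\end{proposition}
\begin{proof}
Let $g$ and $h$ be so large that degree $j$ lies in the range of Theorem~\ref{borel}.
In degrees up to $j$ we may then write $\natural^*$ as a map
\[
S\otimes I_{g+h}\longrightarrow(S\otimes I_g)\otimes(S\otimes I_h).
\]
On $S$ it is the coproduct.
By Proposition~\ref{gluing}, it takes $I_{g+h}$ into $I_g\otimes I_h$.

Compose $\natural^*$ with the augmentations of the two middle factors.
The resulting algebra map to $S\otimes I_h$ is the restriction to $*\times\cE_h$, since the two agree on $S$ and on $I_{g+h}$.
Evaluating it on $x_{g+h}$ and using additivity gives
\[
x_h=\beta_g\otimes1+1\otimes\alpha_h,
\]
where $\beta_g$ is the projection of $x_g$ to $S$ and $\alpha_h$ is the projection of $x_h$ to $I_h$.
In particular, $\beta=\beta_g$ does not depend on the large number $g$.
Projecting the additivity equation to $S\otimes S$ shows that $\beta$ is primitive, so $\beta=\ell\sigma_j$.

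This proves the statement in large genus.
The general case follows by restricting along $*\times\cE_h\to\cE_{g+h}$, which preserves $\sigma_j$ and, by Proposition~\ref{gluing}, algebraic classes.
\end{proof}

\begin{example}\label{kappa}
Euler classes and rational Pontryagin classes are defined for topological tangent bundles.
So the MMM classes of positive degree extend from $B\Diff_\partial(W_{g,1})$ to $B\Homeo_\partial(W_{g,1})$, and hence to $\cE_g$.
They are additive, being fibre integrals.
Therefore they lie in the image of $S\otimes I_g$.
\end{example}

Our main example comes from the delooped Weiss fibre sequence \cite{WeissDalian}, \cite[Theorem 4.17]{Kupers}
\begin{equation}\label{weiss}
B\Diff_\partial(W_{g,1})\longrightarrow\cE_g\overset{o}{\longrightarrow}\cD=B\bigl(B\Diff_\partial(D^{2n})\bigr).
\end{equation}
It is constructed as follows.
The space $B\Diff_\partial(D^{2n})$ is a monoid under stacking of discs.
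It acts on $B\Diff_\partial(W_{g,1})$ by attaching a disc along the complement of $Z$ in the boundary, and the homotopy quotient is $\cE_g$.
Placing discs side by side gives a second, commuting, multiplication, which makes $\cD$ a loop space with product $\mu$.
The map $\natural$ is equivariant with respect to this second multiplication.
Hence $o\circ\natural\simeq\mu\circ(o\times o)$.

The space $\cD$ is simply connected, and it has finite type by \cite[Theorem A]{Kupers}.
Being an iterated loop space, it has $H^*(\cD)=\Sym(P)$, the free graded-commutative algebra on the primitive elements $P$.
By \cite[Theorem A]{KRdiscs}, the groups $\pi_i(B\Diff_\partial(D^{2n}))\otimes\Q$ vanish for $i\le2n-5$.
So $P$ vanishes in degrees at most $2n-4$.

For homogeneous $z\in P$, the classes $o^*z$ form an additive family.
Proposition~\ref{additive} gives linear maps $\ell\colon P\to\Q$ and $\alpha\colon P\to I_g$ such that
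\begin{equation}\label{obstruction}
o^*z=\ell(z)\,\sigma_{|z|}+\alpha(z),
\end{equation}
where $\ell(z)=0$ unless $|z|\in\{2n,2n+4,\dotsc\}$.

\section{A model for the classifying space}\label{sec:model}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $f\colon\cE_g\to B\Gamma_g$ and $f'\colon B\Diff_\partial(W_{g,1})\to B\Gamma_g$ be the natural maps.
By Theorem~\ref{arithmetic} and Proposition~\ref{formality}, we have $f_*\Q\simeq\fA$ for a cdga $\fA$ of algebraic representations of $G_g$.
Lift $\alpha$ to a linear map from $P$ to the cocycles of $\fA^{G_g}$.
Let $\bar P$ be a copy of $P$ with degrees lowered by one and with trivial action.
Define
\[
\fB=\fA\otimes\Sym(\bar P),\qquad d\bar z=\alpha(z).
\]
Let $\partial_j$ be the derivation that vanishes on $\fA$, sends $\bar z$ to $\ell(z)$ if $|z|=j$, and vanishes on the other generators.
These derivations anticommute with each other and with $d$, and $\partial_j=0$ unless $j\in\{2n,2n+4,\dotsc\}$.

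As $\cD$ is simply connected and of finite type, the Eilenberg--Moore theorem applies to the restriction of \eqref{weiss} to each fibre over $B\Gamma_g$.
It gives an equivalence of commutative algebras in local systems
\[
f'_*\Q\simeq\fA\otimes_{C^*(\cD)}\Q .
\]
The algebra $C^*(\cD)\simeq\Sym(P)$ is free.
So its map to $\fA$ is determined up to homotopy by the classes $o^*z\in H^*(\Gamma_g;\fA)$, which are given by \eqref{obstruction}.
We compute the tensor product with the Koszul resolution of $\Q$.
This shows that the sections of $f'_*\Q$ over $B\Delta$ are modelled by
\[
\Omega^*(\Delta;\fA)\otimes\Sym(\bar P),\qquad d\bar z=\alpha(z)+\ell(z)\sigma_{|z|},
\]
which is the cdga \eqref{model}.

The same description holds over any space mapping to $B\Gamma_g$, naturally in that space.
Applied to skeleta, it identifies the spectral sequence of the filtration by form degree with \eqref{ss}.
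The forms $\sigma_j$ vanish on the $1$-skeleton, so there $f'_*\Q$ is the local system $\fB$.
This gives the isomorphism of representations in Part~1.
\end{proof}

Up to isomorphism of filtered algebras, \eqref{model} depends only on the cohomology classes of the forms $\sigma_j$.
Indeed, adding $d\tau_j$ to $\sigma_j$ amounts to the substitution $\bar z\mapsto\bar z+\ell(z)\tau_{|z|}$.

\section{The spectral sequence of the Torelli fibration}\label{sec:ss}

In this section we prove the three parts of Theorem~\ref{degeneration}.

\paragraph{Small genus}
The complex $\fB$ is equivalent to its cohomology, because algebraic representations of $G_g$ are semisimple.
So the spectral sequence of the untwisted complex $\Omega^*(\Delta;\fB)$ degenerates.
The twisting raises the filtration by at least $2n$, whence $d_r=0$ for $2\le r<2n$.

The flat bundle $H\otimes\C$ has trivial rational Chern classes.
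If $x_1,\dotsc,x_{2g}$ are the Chern roots of $\xi$ and of its complement, then $\prod_i(t-x_i)=t^{2g}$, and so $x_i^{2g}=0$.
Thus $\sigma_j=0$ for $j\ge4g$.
If $2g\le n$, we may therefore take all the forms $\sigma_j$ in \eqref{model} to be zero.
This proves Part~1.

\paragraph{Cusp forms}
Let $\fg$ be the Lie algebra of $G_g(\R)$, and let $K$ be a maximal compact subgroup.
For an algebraic representation $V$, the relative Lie algebra complex
\[
C^*\bigl(\fg,K;C^\infty(\Delta\backslash G_g(\R))\otimes V\bigr)
\]
is the complex of $\Delta$-invariant $V\otimes\C$-valued forms on the symmetric space \cite[Chapter VII]{BW}.
By the de Rham theorem, it is connected to $\Omega^*(\Delta;V)\otimes\C$ by natural multiplicative quasi-isomorphisms.
By Chern--Weil theory, we may represent $\sigma_j$ by an invariant form, that is, by an element of $C^j(\fg,K;\C)$.

For any $(\fg,K)$-module $\Pi$ we can then form the filtered complex
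\[
C(\Pi)=\Bigl(C^*(\fg,K;\Pi\otimes\fB),\ d+\sum_j\sigma_j\partial_j\Bigr).
\]
It is an additive functor of $\Pi$, and its spectral sequence has $E_2^{p,q}=H^p(\fg,K;\Pi\otimes H^q(\fB))$.

Let $\mathcal A$ be the module of $K$-finite smooth functions of uniform moderate growth on $\Delta\backslash G_g(\R)$.
Its inclusion into all smooth functions is an isomorphism on $(\fg,K)$-cohomology with algebraic coefficients \cite{BorelReg}.
By Theorem~\ref{main}, the spectral sequence of $C(\mathcal A)$ is therefore the complexification of \eqref{ss}.

Let $\Pi\subset\mathcal A$ be a finite sum of irreducible modules of cusp forms.
Cusp forms decrease rapidly, so they can be integrated against elements of $\mathcal A$.
As $\Pi$ is admissible, this gives a decomposition of $(\fg,K)$-modules
\[
\mathcal A=\Pi\oplus\Pi^\perp,
\]
and the constant functions lie in $\Pi^\perp$.
Hence the spectral sequence of $C(\Pi)$ is a direct summand of \eqref{ss}.

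We define $H^*_{\mathrm{temp}}(\Delta;V)$ as the union of the subspaces $H^*(\fg,K;\Pi\otimes V)$, taken over those $\Pi$ whose irreducible summands are tempered.
For such a $\Pi$, the group $H^p(\fg,K;\Pi\otimes V)$ vanishes unless $p$ lies in an interval that does not depend on $V$ and has length $\operatorname{rank}\fg-\operatorname{rank}K$ \cite[Theorem III.5.1]{BW}.
For our groups this length is $0$ or $1$.
So the spectral sequence of $C(\Pi)$ lies in two adjacent columns, and it degenerates.
This proves Part~2.

\begin{lemma}\label{nontaut}
Suppose that $y\in H^*(B\Diff^\Delta_\partial(W_{g,1});\C)$ is represented in \eqref{ss} by a non-zero element of $H^p_{\mathrm{temp}}(\Delta;H^q(\fB))$.
Then $y$ is not a polynomial in MMM classes.
\end{lemma}
\begin{proof}
The class $y$ has a non-zero projection to the cohomology of $C(\Pi)$ for some tempered $\Pi$.
By Example~\ref{kappa}, a polynomial in MMM classes lies in the image of $S\otimes I_g\otimes\C$.
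So it is represented by a cocycle in $C(\C)\subseteq C(\Pi^\perp)$.
\end{proof}

\paragraph{Large genus}
Let $n$ be odd.
We show that a power of $\sigma_{2n}$ is non-zero in $H^*(\Delta)$ and zero on $B\Diff_\partial(W_{g,1})$.

By the family signature theorem \cite{Atiyah}, $\sigma_{2n}$ pulls back to a multiple of the MMM class $\kappa_{L_n}$.
In $H^*(B\mathrm{SO}(2n))$ we have $p_n=e^2$.
So $L_n$ is a linear combination of $N$ products $c'c''$ of classes of positive degree, where $N$ depends only on $n$.
Cap off the universal bundle to a $W_g$-bundle, and let $\nu$ be the class dual to the resulting section.
The normal bundle of the section is trivial, so $\nu^2=\nu c'=\nu c''=0$.
Hence $c'-\kappa_{c'}\nu$ and $c''-\kappa_{c''}\nu$ have product $c'c''$, and their fibre integrals vanish.

Grigoriev \cite[Theorem 2.7]{Grig} shows that if two even-degree classes on a $W_g$-bundle have vanishing fibre integrals, then the $(2g+1)$st power of the fibre integral of their product is rationally zero.
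Thus $\kappa_{c'c''}^{2g+1}=0$, and so $\sigma_{2n}^{2gN+1}$ vanishes on $B\Diff_\partial(W_{g,1})$.

On the other hand, the Chern classes of $\xi$ generate a subring of $H^*(\mathrm{Sp}_{2g}(\Z))$ that is isomorphic to the cohomology of the Lagrangian Grassmannian of $\C^{2g-2}$.
Up to sign, they correspond to the Chern classes of the tautological bundle; see \cite{vdG} and \cite[Theorem 5.2]{GH}.
This subring injects into $H^*(\Delta)$ by transfer.

Let $a$ be the largest multiple of $n$ with $2a\le g-1$.
The Lagrangian Grassmannian contains the Grassmannian of $a$-planes in $\C^{2a}$.
As $n$ is odd, $\sigma_{2n}$ restricts there to a non-zero multiple of the $n$th power sum $s_n$ of the Chern roots of the tautological $a$-plane bundle.
Up to sign, $\int s_n^{a^2/n}$ is the value of the character of the symmetric group indexed by the $a\times a$ square at a permutation whose cycles all have length $n$.
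The Murnaghan--Nakayama formula for this value has at least one term, and all its terms have the same sign \cite[\S2.7]{JK}.
So $\sigma_{2n}^{a^2/n}\ne0$ in $H^*(\Delta)$.
For large $g$ we have $a^2/n>2gN$, which proves Part~3.

\section{Bundles detecting automorphic classes}\label{sec:closed}

In this section we construct the maps $\Phi_\lambda$, and we prove Theorem~\ref{closed}.
The bundles we use are built from generalised Dehn twists, as in \cite{MF}.

\paragraph{Twisted Pontryagin classes}
Let $n/4<a\le n/2$; there are $\rho$ such integers $a$.
Consider the Serre spectral sequence of the universal oriented $W_g$-bundle, which has rows $0$, $n$ and $2n$.
The vertical Pontryagin class $p_a$ has degree at most $2n$, and it vanishes on the fibre.
So it determines an element of $E_\infty^{4a-n,n}$.
No differential reaches this position, and we obtain a class
\[
u_a\in H^{4a-n}(B\Diff^+(W_g);H^\vee).
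\]
Let $\mathcal P$ be the graded vector space with basis the $u_a$.
For a homogeneous subrepresentation $V\subseteq\Sym(H\otimes\mathcal P)$ of degree $q$, products of these classes give a class $u_V\in H^q(B\Diff^+(W_g);V^\vee)$.
Multiplication by $u_V$ defines a map
\begin{equation}\label{phi}
H^*(\Delta;V)\longrightarrow H^{*+q}(B\Diff^\Delta(W_g)).
\end{equation}
Restricting to the Torelli space gives an equivariant algebra map
\[
u\colon\Sym(H\otimes\mathcal P)\longrightarrow H^*(B\Tor_\partial(W_{g,1})).
\]

Let $e_1,f_1,\dotsc,e_g,f_g$ be the standard basis of $H$, and let $L$ be the Lagrangian spanned by the $f_i$.

\begin{lemma}\label{dehn}
The map $u$ is injective on $\Sym(L\otimes\mathcal P)$.
\end{lemma}
\begin{proof}
Let $J$ be the group of smooth maps $\varphi\colon D^n\to\mathrm{SO}(n+1)$ that equal the identity near the boundary, and for which the induced map $D^n/\partial D^n\to S^n$ has degree zero.
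It acts on $S^n\times D^n$ by $(x,y)\mapsto(\varphi(y)x,y)$.
Choose disjoint copies of $S^n\times D^n$ in $W_{g,1}$ whose cores represent the $e_i$.
The degree condition makes the action on $H$ trivial, so we get a map
\[
(BJ)^g\longrightarrow B\Tor_\partial(W_{g,1}).
\]

Over $BJ\times D^n$ there is a vector bundle $\zeta$ of rank $n+1$, trivialised over the boundary.
Write $p_a(\zeta)=x_a\times[D^n,\partial D^n]$.
The space $BJ$ is a cover of a component of $\Omega^nB\mathrm{SO}(n+1)$.
From the rational homotopy groups of $B\mathrm{SO}(n+1)$ we see that $H^*(BJ)$ is freely generated by the classes $x_a$ with $n/4<a\le n/2$.

Over the $i$th copy of $S^n\times D^n$, the vertical tangent bundle is stably the pullback of $\zeta$ from the $i$th factor of $(BJ)^g$.
Elsewhere it is constant.
Hence $p_a$ pulls back to $\sum_ix_{a,i}\,\epsilon_i$, where $\epsilon_i$ is Poincar\'e dual to $e_i$.
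So $f_i\otimes u_a$ is sent to $\pm x_{a,i}$, and these classes freely generate $H^*((BJ)^g)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{closed}]
The space $\mathcal P$ has dimension $\rho$, and its degrees have the parity of $n$.
By the Cauchy formulae and the hypothesis on $\lambda$, the algebra $\Sym(L\otimes\mathcal P)$ contains a non-zero homogeneous highest weight vector $v$ of weight $\lambda$ for $\mathrm{GL}(L)$.
Let $q$ be its degree.
As $L$ is isotropic, $v$ generates a copy of $V_\lambda$ in $\Sym(H\otimes\mathcal P)$.
We define $\Phi_\lambda$ to be the map \eqref{phi} for this copy.

By Lemma~\ref{dehn}, the equivariant map $u\colon V_\lambda\to H^q(B\Tor_\partial(W_{g,1}))$ is non-zero.
The target is an algebraic representation by Theorem~\ref{main}, and $\Gamma_g$ is Zariski dense.
So this map is a split injection of $G_g$-representations.
It therefore induces an injection
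\[
u_*\colon H^p(\Delta;V_\lambda)\longrightarrow E_2^{p,q},
\]
which takes tempered classes to tempered classes.

Let $x\in H^p(\Delta;V_\lambda)$.
By multiplicativity, the restriction of $\Phi_\lambda(x)$ to $B\Diff^\Delta_\partial(W_{g,1})$ has filtration at least $p$, and it is represented in \eqref{ss} by $u_*x$.
Suppose that $x\neq0$.
If $2g\le n$, or if $x$ is a tempered class with complex coefficients, then $u_*x$ is non-zero in $E_\infty$ by Theorem~\ref{degeneration}.
Hence $\Phi_\lambda(x)\ne0$.
MMM classes restrict to MMM classes, so the last assertion follows from Lemma~\ref{nontaut}.
\end{proof}

\end{document}
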